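\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\usepackage[noabbrev,capitalize]{cleveref}
\usepackage[left=1in,right=1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title{Zeta Functions of Sofic Shifts via Contraction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Kim, Ormes, and Roush determined the zeta functions of mixing shifts of finite type. For the larger class of sofic shifts, the zeta function is rational but may have zeros, and Reutenauer proved that it is $\mathbb N$-rational. In this paper, we determine which functions occur. A rational function is the zeta function of a mixing sofic shift of positive entropy exactly when its orbit counts are nonnegative integers and it has a simple positive pole that is closer to the origin than all of its other zeros and poles. The zeta functions of arbitrary sofic shifts are exactly the finite products of series $1/(1-v)$ with $v$ the generating function of a regular language of nonempty words, and we also describe the irreducible case. It follows that every variety over a finite field has the zeta function of a sofic shift. The proofs are built on the contraction of blocks that underlies Lazard elimination and Nyldon words.
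\end{abstract}

\section{Introduction}

The zeta function of a shift space records how many periodic points it has of each period. In 1970, Bowen and Lanford \cite{bowen} showed that for a shift of finite type it equals $1/\det(I-zA)$, where $A$ is a nonnegative integer matrix. Deciding which functions arise in this way took much longer. Boyle and Handelman \cite{bh} conjectured the answer for mixing shifts of finite type, and Kim, Ormes, and Roush \cite{kor} proved it. The reciprocal of an integer polynomial with constant term $1$ occurs, with positive entropy, precisely when it has a simple dominant pole in $(0,1)$ and the numbers of periodic orbits that it prescribes are nonnegative.

Sofic shifts are the factors of shifts of finite type, or equivalently the shifts recognized by finite automata. Their zeta functions are again rational \cite[Section 6.4]{lm}, but now there can be a numerator. In \cite{br}, Berstel and Reutenauer extended rationality to all regular cyclic languages, motivated by both symbolic dynamics and varieties over finite fields. Reutenauer \cite{reutenauer} then used factorizations of the free monoid to prove that these functions are $\mathbb N$-rational, and Musiker \cite{musiker} related cyclic languages to elliptic curves. These results leave open the inverse problem: which rational functions are zeta functions of sofic shifts? To our knowledge, no answer has been given, even for mixing shifts.

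Our tool comes from the combinatorics of words. In \cite{garg}, Garg studies Nyldon words by writing a circular word as a sequence of blocks and repeatedly \emph{contracting} a block into its left neighbor. This operation goes back to Lazard and Melan\c{c}on \cite{melancon}. Garg uses it to find one representative of each primitive necklace and to produce circular codes, and he observes that it changes the generating function of a code by a geometric series. We contract a whole regular set of blocks at a time. Each such step splits one factor off a zeta function, and we use it both to take a given shift apart and to assemble a shift from a given function.

In this paper, we solve the inverse problem for mixing, irreducible, and arbitrary sofic shifts; the statements are at the end of Section 2. In Section 3, we use contraction to derive the necessary form of the zeta function. In Section 4, we show that after one auxiliary shift and finitely many orbits are removed from a candidate function, what remains has the form $1/(1-v)$ with $v$ nonnegative. In Section 5, we turn this factorization into a sofic shift and prove the main theorems. The proof does not use the theorem of Kim, Ormes, and Roush. Finally, in Section 6, we apply the results to varieties over finite fields, and we show that $\mathbb N$-rationality and nonnegative orbit counts together are not sufficient.

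\section{Background}

All alphabets of shifts and languages are finite. For a set of words $X$, we write $X^*$ for the set of concatenations of words of $X$, and $X^+$ for the concatenations of at least one word. A set $X$ of nonempty words is a \emph{code} if each word of $X^+$ is such a concatenation in only one way. The \emph{generating function} of $X$ is $X(z)=\sum_{x\in X}z^{|x|}$. We denote the coefficient of $z^n$ in a series $v$ by $v_n$.

A \emph{sofic shift} $S$ is the set of label sequences of the bi-infinite paths in a finite directed graph with labeled edges. Equivalently, it is a shift space whose language $L(S)$ of finite factors is regular. It is \emph{irreducible} if for all $x,y\in L(S)$ some word $xty$ lies in $L(S)$, and \emph{mixing} if $t$ can be taken to have any sufficiently large length. Its \emph{entropy} is the exponential growth rate of $L(S)$. We refer to \cite{lm} for these notions.

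Every series $f\in 1+z\mathbb Z[[z]]$ can be written uniquely as
\[
f=\prod_{n\ge1}(1-z^n)^{-e_n(f)}=\exp\sum_{n\ge1}\frac{p_n(f)}{n}z^n .
\]
The numbers $e_n(f)$ are integers, which we call the \emph{orbit counts} of $f$, and
\[
p_n(f)=\sum_{j\mid n}j\,e_j(f).
\]
Both $e_n$ and $p_n$ turn products into sums. The \emph{zeta function} $\zeta_S$ of a shift $S$ is the series whose $n$th orbit count is the number of periodic orbits of length $n$. Thus $p_n(\zeta_S)$ is the number of points fixed by the $n$th power of the shift map. We allow the empty shift, whose zeta function is $1$.

If $f$ is rational, then $f=\prod_\lambda(1-\lambda z)^{-m(\lambda)}$ for finitely many complex numbers $\lambda\neq0$ and nonzero integers $m(\lambda)$. In this case $p_n(f)=\sum_\lambda m(\lambda)\lambda^n$.

\begin{definition}\label{def:perron}
A series $f\in1+z\mathbb Z[[z]]$ is a \emph{Perron function} with \emph{root} $\rho>1$ if
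\begin{enumerate}
\item $f$ is rational;
\item $e_n(f)\ge0$ for all $n$;
\item $1/\rho$ is a simple pole of $f$, and every other pole and every zero has larger modulus.
\end{enumerate}
For rational $f$, the last condition is equivalent to $p_n(f)=\rho^n+O(\theta^n)$ for some $\theta<\rho$.
\end{definition}

\begin{definition}
A series is \emph{regular} if it is the generating function of a regular language of nonempty words. These are the $\mathbb N$-rational series with constant term $0$. For a series $v$ with constant term $0$, we write $v^*=1/(1-v)$. A \emph{star product} is a finite product of series $v^*$ with $v$ regular.
\end{definition}

Regular series are rational, and if $v(z)$ is regular then so is $v(z^d)$. We will need two theorems about them.

\begin{theorem}[Soittola \cite{soittola}]\label{thm:soittola}
A rational series with nonnegative integer coefficients and constant term $0$ is regular if it has exactly one pole of smallest modulus.
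\end{theorem}

\begin{theorem}[B\'eal, Lombardy, and Sakarovitch \cite{bls}]\label{thm:bls}
If two regular languages have the same generating function, then there is a length-preserving bijection between them that is realized by a finite transducer.
\end{theorem}

\begin{corollary}\label{cor:select}
Let $P$ be a regular language with $P(z)=u(z)+u'(z)$, where $u$ and $u'$ are regular series. Then $P$ has a regular subset with generating function $u$.
\end{corollary}
\begin{proof}
Choose regular languages $U,U'$ over disjoint alphabets with generating functions $u,u'$. Apply \cref{thm:bls} to $U\cup U'$ and $P$. The image of $U$ is regular, because finite transducers preserve regularity.
\end{proof}

We can now state our main results.

\begin{theorem}\label{thm:mixing}
A series is the zeta function of a mixing sofic shift of positive entropy if and only if it is a Perron function.
\end{theorem}

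\begin{theorem}\label{thm:general}
Let $f\in1+z\mathbb Z[[z]]$.
\begin{enumerate}
\item The series $f$ is the zeta function of a sofic shift if and only if it is a star product.
\item The series $f$ is the zeta function of an irreducible sofic shift of positive entropy if and only if it is a star product whose radius of convergence is less than $1$ and is a simple pole.
\end{enumerate}
\end{theorem}

A nonempty irreducible sofic shift of entropy zero is a single periodic orbit, so no case is lost by assuming positive entropy.

\section{Contraction}

Let $X$ be a set of nonempty words, which we call \emph{blocks}. A \emph{necklace over $X$} is a nonempty circular sequence of blocks that is not a repetition of a shorter sequence. Its \emph{length} is the sum of the lengths of its blocks, and it \emph{spells} the circular word obtained by concatenating them. Regard $X$ as an alphabet. Each necklace contains one Lyndon word over this alphabet, so unique factorization into Lyndon words \cite[Chapter 5]{lothaire} gives
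\begin{equation}\label{eq:necklace}
\prod_{\nu}\frac{1}{1-z^{|\nu|}}=\frac1{1-X(z)},
\end{equation}
where $\nu$ runs over the necklaces over $X$.

The next lemma is the contraction step of \cite{garg}, applied to a set of blocks rather than a single one.

\begin{lemma}\label{lem:contract}
Let a code $X$ be the disjoint union of $U$ and $V$. Then $U$ and $VU^*$ are codes. The necklaces over $X$ are in bijection with the disjoint union of the necklaces over $U$ and the necklaces over $VU^*$, and corresponding necklaces spell the same circular word.
\end{lemma}
\begin{proof}
Take a sequence of blocks of $X$ that is either circular and contains a block of $V$, or linear and begins with a block of $V$. Contract each block of $U$ into its left neighbor. This is the only way to group the sequence into elements of $VU^*$, since the groups must begin exactly at the blocks of $V$. The linear case shows that $VU^*$ is a code, and $U$ is a code because it is a subset of one. In the circular case, the sequence of groups is a proper repetition exactly when the original sequence is. The remaining necklaces over $X$ contain no block of $V$, and these are the necklaces over $U$.
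\end{proof}

The following necessary condition is in substance Reutenauer's \cite{reutenauer}. We include a short proof, whose induction follows a standard one in Krohn--Rhodes theory.

\begin{proposition}\label{prop:necessary}
The zeta function of a sofic shift is a star product.
\end{proposition}
\begin{proof}
Let $S$ be given by a graph labeled by an alphabet $A$. For $x\in A^+$, let $\varphi(x)$ be the Boolean matrix recording which pairs of vertices are joined by a path labeled $x$. Then $\varphi$ is a morphism to a finite semigroup, and the periodic point $x^\infty$ lies in $S$ if and only if no power of $\varphi(x)$ is zero. Call a code $X$ \emph{settled} if either $x^\infty\in S$ for all $x\in X^+$, or $x^\infty\notin S$ for all $x\in X^+$.

We claim that finitely many applications of \cref{lem:contract} split any regular code $X\subseteq A^+$ into settled regular codes. Let $\Gamma=\varphi(X)$ and $T=\varphi(X^+)$. We induct on the pair $(|T|,|\Gamma|)$, ordered lexicographically. If $|\Gamma|\le1$, then $X$ is settled, since the powers of one matrix are either all nilpotent or all not. So suppose $|\Gamma|\ge2$.\\

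\noindent\textbf{Case 1}: Some $g\in\Gamma$ has $\{g\}\cup gT\neq T$. Let $V=X\cap\varphi^{-1}(g)$ and $U=X\setminus V$. Both $U$ and $VU^*$ are regular. We have $\varphi(U^+)\subseteq T$ and $|\varphi(U)|<|\Gamma|$, while $\varphi((VU^*)^+)\subseteq\{g\}\cup gT$ is smaller than $T$. The inductive hypothesis therefore applies to both codes.\\

\noindent\textbf{Case 2}: Every $g\in\Gamma$ has $\{g\}\cup gT=T$. Given $g\in\Gamma$, choose $g'\in\Gamma$ with $g'\neq g$. Then $g'\in gT$ and $g\in g'T\subseteq gT$, so $gT=T$. As $\Gamma$ generates $T$, we get $tT=T$ for all $t\in T$. Since $|T|\ge2$, the zero matrix is not in $T$, and $X$ is settled.\\

This proves the claim. Apply it to $X=A$, and let $X_1,\dots,X_m$ be those resulting codes whose words give periodic points of $S$. By \cref{lem:contract}, the periodic orbits of $S$ are in length-preserving bijection with the disjoint union of the necklaces over the $X_i$. By \eqref{eq:necklace}, we have $\zeta_S=\prod_i X_i(z)^*$.
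\end{proof}

\begin{example}\label{exa:even}
In the even shift, any two $1$s with only $0$s between them are separated by an even number of $0$s. Contracting the $0$s splits $\{0,1\}$ into the codes $\{0\}$ and $10^*$. Next take $U=1(00)^*$ and $V=10(00)^*$. The codes $\{0\}$ and $U$ give periodic points of the shift, and $VU^*$ gives none. The zeta function is therefore
\[
\frac1{1-z}\cdot\frac{1}{1-\frac{z}{1-z^2}}=\frac{1+z}{1-z-z^2}.
\]
The numerator comes from a pole of $U(z)$.
\end{example}

\begin{lemma}\label{lem:star}
Let $v\ne0$ be a regular series, and let $d$ be the greatest common divisor of the $n$ with $v_n\neq0$. Then either $v=z^d$, or $v^*=f(z^d)$ for a Perron function $f$.
\end{lemma}
\begin{proof}
Write $v=u(z^d)$ and suppose $u\neq z$. Let $f=u^*$, which is rational and has nonnegative orbit counts by \eqref{eq:necklace}. Let $R$ be the radius of convergence of $u$. Either $u$ is a polynomial with $u(1)\ge2$, or $R\le1$ and $R$ is a pole. In both cases there is a unique $r$ with $0<r<\min(1,R)$ and $u(r)=1$. It is a simple zero of $1-u$, since $u'(r)>0$.

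If $|z|\le r$ and $u(z)=1$, then equality in the triangle inequality gives $z^n=r^n$ whenever $u_n\neq0$. These $n$ have greatest common divisor $1$, so $z=r$. Also $f$ has no zero with $|z|\le r$, because $u$ has no pole there. Thus $f$ is a Perron function with root $1/r$.
\end{proof}

\section{Removing Short Orbits}

A Perron function $f$ need not have the form $v^*$ with $v$ nonnegative. In this section, we show that it does once a suitable factor is divided out. Removing short orbits one at a time is an idea of Sch\"utzenberger \cite{schutzen}. Related manipulations of power series appear in \cite{kor} and in the work of Boyle, Buzzi, and G\'omez \cite{bbg}. The additional step here is to remove an auxiliary shift of slightly smaller entropy as well, which makes the remaining periodic point counts satisfy the following monotonicity test. The test is in the spirit of Kaluza's criterion \cite{kaluza} for the signs of a reciprocal series.

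\begin{lemma}\label{lem:positive}
Let $F\in1+z\mathbb Z[[z]]$ and $\rho>0$, and set $s_n=1-p_n(F)/\rho^n$. Suppose that for some $N\ge1$,
\[
1=s_1=\cdots=s_N>s_{N+1}\ge s_{N+2}\ge\cdots\ge0 .
\]
Then $v=1-1/F$ satisfies $v_n=0$ for $n\le N$ and $v_n>0$ for $n>N$.
\end{lemma}
\begin{proof}
Let
\[
T(x)=\sum_{n\ge0}T_nx^n=\exp\sum_{n\ge1}\frac{s_n}{n}x^n.
\]
All $T_n$ are positive. With $x=\rho z$, we have $1/F=(1-x)T(x)$, so $v_n=\rho^n(T_{n-1}-T_n)$ for $n\ge1$. Differentiating the definition of $T$ and using $s_1=1$ gives
\[
nT_n=T_{n-1}+\sum_{j=1}^{n-1}s_{j+1}T_{n-1-j},
\qquad
(n-1)T_{n-1}=\sum_{j=1}^{n-1}s_jT_{n-1-j}.
\]
Subtracting the first identity from the second, we find
\[
n(T_{n-1}-T_n)=\sum_{j=1}^{n-1}(s_j-s_{j+1})T_{n-1-j}.
\]
Every term on the right is nonnegative. The terms with $j<N$ vanish, and the term with $j=N$ is positive.
\end{proof}

\begin{definition}
Let $\beta>1$. A rational series $u$ with integer coefficients has \emph{exact growth} $\beta$ if $u_n=b\beta^n+O(\beta_1^n)$ for some $b>0$ and $\beta_1<\beta$.
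\end{definition}

Such a series has $1/\beta$ as its only pole of smallest modulus. So by \cref{thm:soittola}, it is regular if its coefficients are nonnegative and its constant term is $0$.

\begin{proposition}\label{prop:factor}
Let $f$ be a Perron function with root $\rho$, and let $\gamma<\rho$. Then
\begin{equation}\label{eq:factor}
f=w^*\cdot\prod_{n=1}^N(1-z^n)^{-c_n}\cdot v^*,
\end{equation}
where
\begin{enumerate}
\item $w=az^M+z^{M+1}$ for positive integers $a,M$, and $w^*$ is a Perron function with a root $\beta\in(\gamma,\rho)$;
\item $c_1,\dots,c_N$ are nonnegative integers;
\item $v$ has exact growth $\beta$, with $v_n=0$ for $n\le N$ and $v_n>0$ for $n>N$.
\end{enumerate}
\end{proposition}
\begin{proof}
Choose $\theta<\rho$ such that every zero and pole of $f$ other than $1/\rho$ has modulus at least $1/\theta$. Then $p_n(f)=\rho^n+O(\theta^n)$. After increasing $\gamma$, we may assume that $\max(\theta,\sqrt\rho)<\gamma<\rho$. Since $0\le j\,e_j(f)\le p_j(f)$, we have
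\begin{equation}\label{eq:small}
\sum_{j\le n/2}j\,e_j(f)=O(\rho^{n/2}).
\end{equation}
Every proper divisor of $n$ is at most $n/2$, so $n\,e_n(f)\ge\rho^n/2$ for all large $n$.

We first choose $w$. Let $a=\lceil\gamma^M\rceil$, with $M$ large. By \cref{lem:star}, the series $w^*$ is a Perron function. Its root $\beta$ satisfies $a\beta^{-M}+\beta^{-M-1}=1$, and hence
\[
\gamma<\beta\le(a+1)^{1/M}.
\]
So $\beta\to\gamma$ as $M\to\infty$. We have $e_n(w^*)=0$ for $n<M$. Also $1-w$ has degree $M+1$, so $p_n(w^*)$ is a sum of $M+1$ terms of modulus at most $\beta^n$. If $M$ is large enough, then $\beta<\rho$ and, for all $n\ge M$,
\[
n\,e_n(w^*)\le p_n(w^*)\le(M+1)\beta^n\le\rho^n/2\le n\,e_n(f).
\]
Fix such an $M$. Then $c_n=e_n(f)-e_n(w^*)$ is nonnegative for every $n$.

We next choose $N$. Let
\[
F=f\cdot(1-w)\cdot\prod_{n=1}^N(1-z^n)^{c_n}.
\]
The orbit counts of $F$ vanish up to $N$, so $p_n(F)=0$ for $n\le N$. For $n>N$, we have
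\[
\rho^n-p_n(F)=\bigl(\rho^n-p_n(f)\bigr)+p_n(w^*)+\sum_{j\mid n,\ j\le N}j\,c_j .
\]
Each $j$ in the last sum is a proper divisor of $n$, and $0\le c_j\le e_j(f)$. By \eqref{eq:small}, that sum is $O(\rho^{n/2})$, with a constant that does not depend on $N$. Since $\theta$ and $\sqrt\rho$ are less than $\beta$, there are constants $C$ and $\beta_1<\beta$, independent of $N$, such that
\[
\bigl|\rho^n-p_n(F)-\beta^n\bigr|\le C\beta_1^n\qquad(n>N).
\]
In the notation of \cref{lem:positive}, this says that $s_n=(\beta/\rho)^n(1+\varepsilon_n)$ for $n>N$, where $|\varepsilon_n|\le C(\beta_1/\beta)^n$. For large $N$, the numbers $s_{N+1},s_{N+2},\dots$ therefore lie in $(0,1)$ and decrease. Fix such an $N$ and let $v=1-1/F$. Then \eqref{eq:factor} holds, and \cref{lem:positive} gives the signs of the $v_n$.

Finally, we have
\[
1-v=\frac1f\cdot w^*\cdot\prod_{n=1}^N(1-z^n)^{-c_n}.
\]
As $\max(1,\theta)<\beta<\rho$, the first and last factors have no pole with $|z|\le1/\beta$ and do not vanish at $1/\beta$. The only pole of $w^*$ in this disc is a simple one at $1/\beta$, so the same is true of $v$. Thus $v_n=b\beta^n+O(\beta_2^n)$ for some $b\neq0$ and $\beta_2<\beta$, and $b>0$ because the $v_n$ are nonnegative.
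\end{proof}

\section{Constructing the Shift}

The first two factors in \eqref{eq:factor} are the zeta function of an obvious shift $Y$. For the third, we need a regular code with generating function $v$. As in \cref{exa:even}, the long words of this code give rise to periodic points of their own, and these have to be accounted for. We obtain the code by contracting words of $Y$ into marker blocks on their left, so that all such periodic points already lie in $Y$.

\begin{proposition}\label{prop:build}
Let $f$ be a Perron function with root $\rho$, and let $d\ge1$. Let $Y'$ be a possibly empty sofic shift such that $L(Y')$ has $O(\gamma^n)$ words of length $dn$, for some $\gamma<\rho$. Then there is an irreducible sofic shift $S$ with
\[
\zeta_S(z)=f(z^d)\,\zeta_{Y'}(z).
\]
If $d=1$, then $S$ is mixing.
\end{proposition}
\begin{proof}
Take $w,c_n,v,\beta,N$ from \cref{prop:factor}. Consider a graph made of $a$ cycles of length $dM$ and one cycle of length $d(M+1)$, which share one vertex and are otherwise disjoint. Give its edges distinct labels. By \eqref{eq:necklace}, the resulting shift has zeta function $w^*(z^d)$. Let $Y$ be the union, over disjoint alphabets, of this shift, the shift $Y'$, and $c_n$ periodic orbits of length $dn$ for each $n\le N$. Then $Y$ is sofic, and \eqref{eq:factor} gives
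\begin{equation}\label{eq:Y}
\zeta_Y(z)\cdot v^*(z^d)=f(z^d)\,\zeta_{Y'}(z).
\end{equation}

Let $L$ be the set of words in $L(Y)$ whose length is divisible by $d$, including the empty word, and write $L(z)=y(z^d)$. The adjacency matrix of our graph is irreducible, with period $d$ and spectral radius $\beta^{1/d}$. Its $d$th power is thus a direct sum of primitive matrices of spectral radius $\beta$. The other parts of $Y$ contribute $O(1+\gamma^n)$ to $y_n$. So $y$ has exact growth $\beta$, and clearly $y_n\ge1$ for all $n\geq0$. Hence there are constants $b_0,b_1>0$ such that
\[
b_0\beta^n\le y_n\le b_1\beta^n\quad(n\ge0),
\qquad
b_0\beta^n\le v_n\le b_1\beta^n\quad(n>N).
\]
Choose integers $R>N$ and $k\geq1$ with $b_1\beta^{-R}\le b_0/2$ and $kb_0/\beta\ge2b_1$. Set
\[
u=v-z^Ry,\qquad u'=kzy-u.
\]
We have $u_n=0$ for $n\le N$, and $b_0\beta^n/2\le u_n\le b_1\beta^n$ for $n>N$. We also have $u'_0=0$, and $u'_n\ge b_1\beta^n$ for $n\ge1$. So both series have nonnegative coefficients and exact growth $\beta$. By \cref{thm:soittola}, both are regular.

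Now choose \emph{markers} $m_0,m_1,\dots,m_k$, where $m_0$ is a word of length $dR$ and the others are words of length $d$. They are written with new letters, and no letter is used twice among them. The regular language $\{m_1,\dots,m_k\}L$ has generating function $u(z^d)+u'(z^d)$. By \cref{cor:select}, it has a regular subset $Z_1$ with generating function $u(z^d)$. Let
\[
Z=m_0L\cup Z_1 .
\]
Then $Z$ is regular and $Z(z)=v(z^d)$.

Let $S$ be the shift whose language consists of the factors of words of $Z^*$. This language is regular, so $S$ is sofic. Any two of its words extend to words of $Z^*$, and any word of $Z^*$ can be placed between those. So $S$ is irreducible. If $d=1$, then $Z$ has words of every length greater than $N$, so $S$ is mixing. It remains to count the periodic orbits of $S$, which are of two kinds.\\

\noindent\textbf{Case 1}: The orbit contains no letter of a marker. A factor of a word of $Z^*$ with no such letter is a factor of a word of $L$, so the orbit lies in $Y$. Conversely, every word of $L(Y)$ extends to a word of $L$, and $m_0L\subseteq Z$, so $Y\subseteq S$. These orbits contribute the factor $\zeta_Y$.\\

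\noindent\textbf{Case 2}: The orbit contains a letter of a marker. Then it contains that whole marker. Cut its circular word in front of each marker. The pieces lie in $Z$, since in a word of $Z^*$ the markers are exactly where the words of $Z$ begin. The cuts are determined by the letters, so this gives a length-preserving bijection between these orbits and the necklaces over $Z$. By \eqref{eq:necklace}, they contribute the factor $v^*(z^d)$.\\

The proposition now follows from \eqref{eq:Y}.
\end{proof}

For the converse statements, we recall a standard estimate.

\begin{lemma}\label{lem:count}
Let $S$ be an irreducible sofic shift of entropy $\log\rho>0$. Then there are $d\ge1$ and $\theta<\rho$ such that
\[
p_n(\zeta_S)=
\begin{cases}
d\rho^n+O(\theta^n)&\text{if }d\mid n,\\
O(\theta^n)&\text{otherwise.}
\end{cases}
\]
If $S$ is mixing, then $d=1$.
\end{lemma}
\begin{proof}
We use the following facts from \cite[Sections 3.3, 4.3, and 4.4]{lm}. The shift $S$ is presented by an irreducible graph in which the edges leaving any vertex have distinct labels, and whose adjacency matrix $B$ has spectral radius $\rho$. The graph can be chosen so that there is a word $s\in L(S)$ for which all paths labeled $s$ end at the same vertex. Also, every proper subshift of $S$ has smaller entropy.

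A point of period $n$ that contains $s$ is the label of exactly one bi-infinite path, and so of exactly one closed path of length $n$. The points avoiding $s$ form a proper subshift. Hence there are $O(\theta^n)$ of them with period $n$, for some $\theta<\rho$, and each is the label of boundedly many closed paths of length $n$. It follows that $p_n(\zeta_S)=\operatorname{tr}B^n+O(\theta^n)$. After increasing $\theta$ if necessary, the Perron--Frobenius theorem gives the estimate, with $d$ the period of $B$.

If $S$ is mixing, then $L(S)$ contains words $sts$ with $t$ of every large length. These give closed paths of every large length, so $d=1$.
\end{proof}

\begin{proof}[Proof of \cref{thm:mixing}]
The zeta function of a mixing sofic shift of positive entropy has nonnegative orbit counts. It is rational by \cref{prop:necessary}, so it is a Perron function by \cref{lem:count}. Conversely, given a Perron function, apply \cref{prop:build} with $d=1$ and $Y'$ empty. The resulting shift has exponentially many periodic points, so its entropy is positive.
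\end{proof}

\begin{proof}[Proof of \cref{thm:general}]
Both conditions are necessary by \cref{prop:necessary} and \cref{lem:count}.

Suppose $f$ is a star product. By \cref{lem:star}, we can write $f=g_1\cdots g_m$, where each $g_i$ is either $1/(1-z^{d_i})$ or a Perron function evaluated at $z^{d_i}$. In the first case, $g_i$ is the zeta function of a single periodic orbit $S_i$. In the second, \cref{prop:build} with $Y'$ empty gives an irreducible sofic shift $S_i$ with zeta function $g_i$. The union of the $S_i$ over disjoint alphabets has zeta function $f$, which proves (1).

For (2), let $r_i$ be the radius of convergence of $g_i$. The function $g_i$ is finite and positive on $[0,r_i)$ and has a simple pole at $r_i$. So the radius of convergence of $f$ is $r=\min_i r_i$, and the order of the pole at $r$ is the number of $i$ with $r_i=r$. By hypothesis, there is only one such index, say $i=1$, and $r<1$. Thus $g_1=f_1(z^d)$ for a Perron function $f_1$ with root $\rho=r^{-d}$.

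The entropy of $S_i$ is $-\log r_i$, by \cref{lem:count} when $r_i<1$ and trivially otherwise. So the union $Y'$ of $S_2,\dots,S_m$ has $O(\gamma^n)$ words of length $dn$ for some $\gamma<\rho$. Applying \cref{prop:build} to $f_1$, $d$, and $Y'$ gives an irreducible sofic shift with zeta function $f$. Its entropy is positive because $r<1$.
\end{proof}

\section{Applications}

Let $V$ be a scheme of finite type over $\mathbb F_q$. Its zeta function $Z_V$ is the series with $p_n(Z_V)=\#V(\mathbb F_{q^n})$. The orbit counts of $Z_V$ are the numbers of closed points of each degree, so they are nonnegative integers. Dwork \cite{dwork} proved that $Z_V$ is rational. Lang and Weil \cite{langweil} proved that if $V$ is geometrically irreducible of dimension $r$, then
\[
\#V(\mathbb F_{q^n})=q^{nr}+O\bigl(q^{n(r-1/2)}\bigr).
\]
The next result makes the analogy of Berstel and Reutenauer \cite{br} between varieties and regular languages exact at the level of zeta functions.

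\begin{corollary}\label{cor:variety}
For every scheme $V$ of finite type over $\mathbb F_q$, there is a sofic shift $S$ with $\zeta_S=Z_V$. If $V$ is geometrically irreducible of positive dimension, then $S$ can be chosen to be mixing.
\end{corollary}
\begin{proof}
In the geometrically irreducible case, the two theorems just quoted show that $Z_V$ is a Perron function, and \cref{thm:mixing} applies.

In general, we may assume that $V$ is reduced. By Noetherian induction, it is a finite disjoint union of smooth connected affine locally closed subschemes, and $Z_V$ is the product of their zeta functions. Each piece is geometrically irreducible over its field of constants, say $\mathbb F_{q^d}$. Its zeta function over $\mathbb F_q$ is then $1/(1-z^d)$ if it is a point, and a Perron function evaluated at $z^d$ otherwise. Realize each factor by a periodic orbit or by \cref{prop:build}, and take the disjoint union.
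\end{proof}

In particular, $Z_V$ is $\mathbb N$-rational. Moreover, the nonempty words $x$ with $x^\infty\in S$ form a regular language that is closed under conjugation, powers, and roots, and it has exactly $\#V(\mathbb F_{q^n})$ words of length $n$.

\begin{remark}
The proof of \cref{cor:variety} uses the rationality of $Z_V$, so it does not give a new proof of Dwork's theorem.
\end{remark}

The conditions in \cref{def:perron} can be checked by a finite computation. Indeed, once (1) and (3) hold, the estimate at the start of the proof of \cref{prop:factor} shows that $e_n(f)>0$ beyond an explicit bound.

\begin{example}
Let $f=(1-3z+4z^2)/(1-3z)$. Its zeros have modulus $1/2$, so $|p_n(f)-3^n|\le2^{n+1}$. The first values of $p_n(f)$ are $0,8,36,112$, which give orbit counts $0,4,12,26$. For $n\ge5$, we have
\[
p_n(f)\ge\frac{3^n}{2}>\frac72\cdot3^{n/2}\ge\sum_{j\le n/2}|p_j(f)|,
\]
so $e_n(f)>0$ by M\"obius inversion. Hence $f$ is the zeta function of a mixing sofic shift, of entropy $\log3$ and with no fixed point.
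\end{example}

Lastly, we show that the star product condition cannot be weakened to $\mathbb N$-rationality together with nonnegative orbit counts.

\begin{example}\label{exa:no}
Let
\[
f=\frac{1+5z}{(1-5z)(1-4z)},\qquad p_n(f)=5^n-(-5)^n+4^n.
\]
Both $f$ and $\sum_n p_n(f)z^n$ are $\mathbb N$-rational. We have $e_1(f)=14$ and $e_2(f)=1$. For $n\ge3$,
\[
p_n(f)\ge4^n>\frac{15}4\cdot5^{n/2}\ge\sum_{j\le n/2}p_j(f),
\]
so all orbit counts are positive.

Suppose $f$ were a star product. One of its factors would have radius of convergence $1/5$. By \cref{lem:star}, this factor would contribute $(d+o(1))5^n$ to $p_n(f)$ as $n$ runs over the multiples of some $d$, and the other factors would contribute nonnegative amounts. But $p_n(f)=4^n$ for even $n$. So $f$ is not the zeta function of any sofic shift.
\end{example}

\section{Further Directions}

\cref{thm:mixing} is a numerical test, while \cref{thm:general} asks for a factorization to exist. \cref{exa:no} shows that a numerical test for the general case must compare growth rates across residue classes.

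\begin{question}
Is there an algorithm that decides whether a given rational function is a star product?
\end{question}

Our construction uses many marker letters, and we have not tried to control the number of states. A shift on $k$ letters has at most as many orbits of each length as the full shift on $k$ letters.

\begin{question}
Suppose a Perron function $f$ with root less than $k$ satisfies $e_n(f)\le e_n(1/(1-kz))$ for all $n$. Must it be the zeta function of a mixing sofic shift on $k$ letters?
\end{question}

Finally, the shift in \cref{cor:variety} is built from the point counts alone.

\begin{question}
Can a sofic shift with zeta function $Z_V$ be constructed directly from the equations of $V$, without knowing that $Z_V$ is rational?
\end{question}

\end{document}
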